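# Optimal gaps for indices of Fano orbifolds and complex singularity exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an effective ascending chain condition for the fractional indices of Fano orbifolds, and more generally of klt Fano pairs with standard coefficients. In every dimension, the resulting gaps are optimal below each integer and each number $m+1/q$, and they are given by Sylvester's recursion. No assumption is made on the Picard number or on the Gorenstein index. As an application, we obtain Kollár's conjectured optimal gap for complex singularity exponents in any number of variables, on any klt germ, under a numerical hypothesis on the divisor computing the exponent. The proof studies the Harder–Narasimhan filtration of the tangent sheaf of a cone, for a movable class chosen by a variational principle.

**Contents**

§0. Introduction
§1. The cone over a polarized Fano pair
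§2. Slopes and a Wronskian inequality
§3. Leaves of the Harder–Narasimhan foliations
§4. Simultaneous bounds for nested foliations
§5. Proof of the Main Theorem
§6. Gaps for Fano indices and singularity exponents

**Key words:** complex singularity exponent, log canonical threshold, Fano orbifold, Fano index, ascending chain condition, Sylvester sequence, Harder–Narasimhan filtration, foliation

**A.M.S. Classification:** 14B05, 14E30, 14J45, 32S05

## §0. Introduction

The ascending chain condition for complex singularity exponents, discussed in [DK01, Remark 3.5], is now a theorem ([dFEM10], [HMX14]). These proofs do not tell how wide the gaps are. The expected answer involves the numbers
$$S_0(q)=q,\qquad S_{i+1}(q)=S_i(q)\big(S_i(q)+1\big).$$
We write $S_i=S_i(1)$, so that $S_1,S_2,S_3,S_4,\ldots=2,6,42,1806,\ldots$

Kollár suggested ([Kol97], [Kol08]) that an exponent $c_0(f)<1$ in $n$ variables is at most $1-1/S_n$. This value is reached by $z_1^2+z_2^3+z_3^7+\cdots+z_n^{S_{n-1}+1}$. The bound was established for $n\le3$ in [Kol94], and the general case is open.

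By adjunction, such an exponent is the ratio between the anticanonical class of a Fano pair and an ample class. Our aim is to find the optimal gaps for these ratios in all dimensions.

**0.1. Definition.** *A Fano pair is a complex projective klt pair $(X,\Delta)$ of dimension $d\ge1$, with $-(K_X+\Delta)$ ample and*
$$\Delta=\sum_P\Big(1-\frac1{m_P}\Big)P,\qquad m_P\in\mathbb Z_{\ge1},$$
*where $P$ runs over the prime divisors of $X$. The Fano spectrum $\mathcal R_d$ is the set of numbers $r$ such that $-(K_X+\Delta)\equiv rL$ for some Fano pair of dimension $d$ and some Cartier divisor $L$.*

Fano orbifolds, with or without isotropy in codimension one, are the Fano pairs with quotient singularities. The ascending chain condition for Fano indices was proved by Alexeev for surfaces [Ale88] and for large indices [Ale91], and by Hacon, McKernan and Xu in general [HMX14, Cor. 1.10]. We prove the following sharp form of it.

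**0.2. Theorem.** *Let $t=m+a/q$, with integers $0\le m\le d$ and $1\le a\le q$.*

(1) *Every $r\in\mathcal R_d$ with $r<t$ satisfies $t-r\ge1/S_{d+1-m}(q)$.*

(2) *If $a$ divides $q+1$, the largest element of $\mathcal R_d$ smaller than $t$ is exactly*
$$t-\frac1{S_{d-m}\big(q(q+1)/a\big)}.$$

*In particular, for $k=1,\ldots,d+1$, the largest element of $\mathcal R_d$ smaller than $k$ is $k-1/S_{d+2-k}$.*

The polarizations coming from singularities need not be Cartier, so we work with a wider class. A $\mathbb Q$-divisor is called *$\Delta$-integral* if its coefficient along each $P$ lies in $\frac1{m_P}\mathbb Z$.

**0.3. Definition.** *Let $L$ be an ample $\mathbb Q$-Cartier $\Delta$-integral divisor on a Fano pair, with $-(K_X+\Delta)\equiv rL$. We call $L$ an admissible polarization of index $r$ if:*

(a) *$L^{\dim W}\cdot W\ge1$ for every subvariety $W\subset X$;*

(b) *$X$ is covered by Zariski open sets $U$ on which $L$ differs by a principal divisor from an effective divisor $D_U$ such that $(U,\Delta+rD_U)$ is log canonical.*

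A Cartier polarization is always admissible, with $D_U=0$.

**0.4. Main Theorem.** *Let $n=d+1$ and $0\le m\le n$. Let $y_1,\ldots,y_n$ be rational numbers with*
$$y_1=\cdots=y_m=1>y_{m+1}>\cdots>y_n>0,$$
*and put $c_j=y_1+\cdots+y_j$. Let $t$ be a real number such that, for each $j>m$,*
$$]c_j,t[\ \text{ contains no fraction with denominator}\ \le\frac1{y_1\cdots y_j}.\tag{0.4.1}$$
*Then no admissible polarization of a $d$-dimensional Fano pair has its index in $]c_n,t[$.*

This gives an explicit gap below every real number, and so a new proof of the ascending chain condition for $\mathcal R_d$ (see 6.2). For singularities we get the following.

**0.5. Corollary.** *Let $f$ be a function on a klt germ $(Y,0)$ of dimension $n\ge2$, with $c_0(f)<1$. Let $E$ be the exceptional divisor of a plt blow-up of $0$ which computes $c_0(f)$, and let $D$ be the restriction to $E$ of the strict transform of $\operatorname{div}f$. Assume that $D^{\dim W}\cdot W\ge1$ for all subvarieties $W\subset E$, for instance that $D$ is Cartier. Then*
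$$c_0(f)\le1-1/S_n.$$

On a singular germ, $c_0(f)$ means the log canonical threshold. After cutting by hyperplanes, every exponent below $1$ which is not of the form $1/k$ is computed by such a divisor $E$. The hypothesis on degrees is thus the only thing separating 0.5 from Kollár's conjecture. It is a real restriction (Example 6.5), and we do not prove the conjecture in general.

Here is an outline of the proof. We pass to an $n$-dimensional cone over $X$. For each movable curve class on $X$, the tangent sheaf of the cone has slopes $x_1\ge\cdots\ge x_n$ with sum $r$. They play the role of the weights of a quasi-homogeneous polynomial.

A step of rank $j$ of the Harder–Narasimhan filtration, with $x_j>0$, is an algebraic foliation. A Wronskian estimate bounds the denominators occurring at infinity on its leaves by $1/(x_1\cdots x_j)$ (§2, §3). However, this constrains only curves inside the leaves, and when the Picard number exceeds one these curves may have nothing to do with the class we started from.

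We therefore choose the class which minimizes the largest of the numbers $x_1+\cdots+x_j-c_j$. The main new point, proved in §4, is that all the foliations which reach this maximum can be improved at the same time. This contradicts the choice of the class (§5).

Several ingredients come from earlier work.

- Bounding spaces of sections by jets and tangent slopes is done by Lyu–Zhang [LZ26] in the semistable case, and by Bie–Yu [BY26] with all the slopes. Our §2 is a version along the leaves of a foliation.
- The algebraicity of the leaves follows the principle of Bost [Bos01] and Bogomolov–McQuillan [BM16]; see also [CP19].
- The comparison of products in §5 is Soundararajan's argument for Egyptian fractions [Sou05]. The numbers $a/q$ in 0.2 (2) are those considered by Nathanson [Nat23].
- The toric model for the whole argument is the product-sum inequality for lattice simplices ([Ave12], [AKN15]).

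## §1. The cone over a polarized Fano pair

Until the end of §5, we fix a Fano pair $(X,\Delta)$ of dimension $n-1$ and an admissible polarization $L$ of index $r=p/N$, written in lowest terms. Put $B=-(K_X+\Delta)$.

Since $H^1(\mathcal O)=0$ on $X$ and on its resolutions, the group $\operatorname{Cl}(X)$ is finitely generated, and $\ell(NB-pL)=\operatorname{div}g$ for some $\ell\ge1$ and some rational function $g$. Let $X'$ be the normalization of $X$ in $\mathbb C(X)(g^{1/\ell})$. Its ramification index over $P$ is the denominator of the coefficient of $P$ in $NB-pL$, and this divides $m_P$. The crepant pull-back of $(X,\Delta)$ is therefore a Fano pair, and the pull-back of $L$ is admissible of the same index. Replacing $X$ by $X'$, we may assume that $NB-pL$ is a principal divisor.

Choose integers $\alpha,\beta$ with $\alpha p+\beta N=1$, and set $H=\alpha B+\beta L$. Then $NH-L$ and $pH-B$ are principal. In particular, the coefficient of $P$ in $H$ has denominator exactly $m_P$. Following Demazure [Dmz88], we put
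$$Z=\operatorname{Spec}_X\bigoplus_{i\in\mathbb Z}\mathcal O_X(\lfloor iH\rfloor)s^i,\qquad R=\bigoplus_{i\ge0}H^0(X,\lfloor iH\rfloor)s^i .$$
The variety $Z$ is normal of dimension $n$. Its function field is $K=\mathbb C(X)(s)$, which is also the fraction field of $R$. It carries a $\mathbb C^*$-action with quotient $\pi:Z\to X$, and $\pi^*P$ is $m_P$ times a prime divisor. For a rational function $g$ and a rational top form $\omega$ on $X$, we have
$$\operatorname{div}(gs^i)=\pi^*(\operatorname{div}g+iH),\qquad\operatorname{div}\Big(\omega\wedge\frac{ds}s\Big)=\pi^*(\operatorname{div}\omega+\Delta).$$

We give $s$ the *weight* $1/N$, so that sections of $L$ have weight $1$. We write $R_e$ for the part of $R$ of weight $e$, and $R_{\le e}$ for the sum of the parts of weight at most $e$. The Euler field is $\mathfrak e=s\,\partial/\partial s$.

Fix an integer $\iota\ge1$ such that $\iota L$ is Cartier. An affine open set $U\subset X$ will be called *small* if $\iota L$ is trivial on $U$ and 0.3 (b) holds on $U$. On $\pi^{-1}(U)$ there are then two distinguished homogeneous functions:

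- a unit $\tau=\tau_U$ of weight $\iota$;
- a regular function $f_U$ of weight $1$, with divisor $\pi^*D_U$.

The map $(\pi,\tau):\pi^{-1}(U)\to U\times\mathbb C^*$ is finite, with ramification index $m_P$ over $P\times\mathbb C^*$ and no other ramification in codimension one. Hence $Z$ is klt. Since $pH-B$ is principal, $Z$ carries a homogeneous $n$-form $\Omega$ of weight $r$ with $\operatorname{div}\Omega=0$.

**1.1. Notation.** Let $u$ be a divisorial valuation of $K$, with value group $\mathbb Z$. We say that $u$ *lies over* $U$ if $u\ge0$ on $\mathcal O(U)$. Every $u$ lies over some small $U$. We set
$$A(u)=1+\operatorname{ord}_u\Omega\in\mathbb Z,\qquad b(u)=-u(\tau_U)/\iota .$$
The number $b(u)$ does not depend on $U$. It is positive when $u$ is centered at infinity on the cone.

**1.2. Lemma.** *Let $u$ lie over the small open set $U$.*

(1) *If $h$ is regular on $\pi^{-1}(U)$ and homogeneous of weight $e$, then $u(h)\ge-e\,b(u)$.*

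(2) *$A(u)\ge r\,u(f_U)$.*

*Proof.* (1) follows from $h^{N\iota}\in\tau^{Ne}\mathcal O(U)$.

For (2), the pluriform $\Omega^{\otimes N}/f_U^p$ has weight zero. So it equals $\omega_0\otimes(ds/s)^{\otimes N}$, where $\omega_0$ is a rational $N$-canonical form on $X$ with divisor $-N(\Delta+rD_U)$ on $U$. Hence $A(u)-r\,u(f_U)$ is the log discrepancy of $u$ for the product of $(U,\Delta+rD_U)$ and $(\mathbb P^1,0+\infty)$. This product is log canonical. $\square$

## §2. Slopes and a Wronskian inequality

Let $\mathcal K$ be the set of linear forms $\lambda$ on $\operatorname{Cl}(X)_{\mathbb R}$ which are nonnegative on effective divisors and satisfy $\lambda(L)=1$. These are the normalized movable curve classes. As $L$ lies in the interior of the effective cone, $\mathcal K$ is a nonempty compact convex set.

By a *homogeneous sheaf* we mean a $\mathbb C^*$-equivariant torsion-free coherent sheaf $\mathcal E$ on $Z$. Duals and tensor operations are taken in the reflexive sense. Choose a homogeneous rational section of $\det\mathcal E$, of weight $e$ and with divisor $\pi^*G$. We put
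$$c_1(\mathcal E)=G-eL\in\operatorname{Cl}(X)_{\mathbb Q},\qquad\deg_\lambda\mathcal E=\lambda(c_1(\mathcal E)).$$
This does not depend on the section. A free sheaf with one generator of weight $e$ has degree $-e$. The section $\Omega^{-1}$ shows that $\deg_\lambda T_Z=r$ for all $\lambda\in\mathcal K$.

**2.1. Lemma.** *For $\lambda\in\mathcal K$, every homogeneous sheaf has a Harder–Narasimhan filtration by saturated homogeneous subsheaves. Count its slopes with multiplicities. Then:*

(1) *A homogeneous subsheaf of rank $j$ has degree at most the sum of the $j$ largest slopes.*

(2) *The slopes of duals and of symmetric and exterior powers are those of the corresponding construction applied to a direct sum of line bundles with the same slopes.*

(3) *The sum of the $j$ largest slopes is a convex lower semi-continuous function of $\lambda$.*

*Proof.* Take a finite Galois cover $\gamma:\widetilde X\to X$ such that $\gamma^*H$ is integral. Outside a set of codimension $2$, the $\mathbb C^*$-bundle of $\gamma^*H$ maps finitely onto $Z$. In this way a homogeneous sheaf $\mathcal E$ gives a Galois-equivariant vector bundle on the complement of a codimension $2$ subset of $\widetilde X$, with first Chern class $\gamma^*c_1(\mathcal E)$. Saturated homogeneous subsheaves correspond to saturated Galois-invariant subsheaves.

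Pushing divisors forward to $X$ and applying $\lambda/\deg\gamma$ defines a movable class on a resolution of $\widetilde X$. This class vanishes on the exceptional divisors. For an arbitrary movable class, Harder–Narasimhan filtrations exist and are unique, and tensor products of semistable sheaves are semistable ([GKP16, §2 and §4]). Uniqueness makes the filtration Galois-invariant. This gives the first assertion, as well as (1) and (2).

For (3), the sum of the $j$ largest slopes is the supremum of the convex combinations of degrees of subsheaves whose ranks average to $j$. It is thus a supremum of linear functions of $\lambda$. $\square$

For the rest of this section and for §3, fix $\lambda\in\mathcal K$, and let $x_1\ge\cdots\ge x_n$ be the slopes of $T_Z$. Let $\mathcal F\subset T_Z$ be a step of the filtration, possibly $T_Z$ itself. We denote its rank by $j$, and assume $x_j>0$. Put
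$$\Pi=x_1\cdots x_j.$$

The slopes of $\Lambda^2\mathcal F$ are at least $2x_j$, so they exceed those of $T_Z/\mathcal F$. The Lie bracket $\Lambda^2\mathcal F\to T_Z/\mathcal F$ therefore vanishes, and $\mathcal F$ is a foliation. Let $F\subset\operatorname{Der}_{\mathbb C}K$ be its generic fibre, and let $k\subset K$ be the field of functions killed by $F$.

**2.2. Proposition.** *Let $\rho(e)$ be the dimension of the $k$-span of $R_{\le e}$ in $K$. Then*
$$\liminf_{e\to+\infty}\ \frac{j!\,\rho(e)}{e^j}\le\frac1\Pi .$$

*Proof.* Let $\nu_1\le\nu_2\le\cdots$ be the numbers $\alpha_1x_1+\cdots+\alpha_jx_j$, $\alpha\in\mathbb N^j$, listed with multiplicities. Let $h_1,\ldots,h_M\in R$ be homogeneous of weights $e_1,\ldots,e_M$, and linearly independent over $k$. We claim that
$$e_1+\cdots+e_M\ge\nu_1+\cdots+\nu_M.\tag{2.2.1}$$

Let $\mathcal V$ be the free sheaf with generators of weights $e_1,\ldots,e_M$. For $i\ge0$, let $\mathcal V^i\subset\mathcal V$ be the saturated homogeneous subsheaf of vectors $(g_1,\ldots,g_M)$ such that
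$$\sum_a g_a\,\partial_1\cdots\partial_l h_a=0\qquad\text{for all } 0\le l<i\text{ and all }\partial_1,\ldots,\partial_l\in F.$$

Differentiating these relations shows that the generic fibre of $\bigcap_i\mathcal V^i$ is stable under $F$, acting coordinatewise. Its basis in reduced echelon form then has entries in $k$. Since the $h_a$ are independent over $k$, this space is zero. So $\mathcal V^i=0$ for large $i$.

For $(g_a)\in\mathcal V^i$, the expression $\sum g_a\partial_1\cdots\partial_ih_a$ is $\mathcal O_Z$-multilinear and symmetric in $\partial_1,\ldots,\partial_i\in\mathcal F$, because the terms of lower order vanish. It is regular because the $h_a$ are regular on $Z$. We obtain equivariant injections
$$\mathcal V^i/\mathcal V^{i+1}\hookrightarrow(\operatorname{Sym}^i\mathcal F)^*.$$
The slopes of the right hand side are the numbers $-\sum\alpha_lx_l$ with $|\alpha|=i$. Applying 2.1 (1) and summing over $i$, we get $-\sum e_a=\deg_\lambda\mathcal V\le-\sum\nu_a$. This is (2.2.1).

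Suppose now that $\rho(e)\ge ve^j/j!$ for all large $e$, with $v>0$. Choose a homogeneous $k$-basis $h_1,h_2,\ldots\in R$ of $kR$ which is adapted to the filtration by the spaces $kR_{\le e}$. Its weights satisfy $e_a\le(j!\,a/v)^{1/j}$ for large $a$. Counting lattice points in a simplex gives $\nu_a\sim(j!\,\Pi a)^{1/j}$. Letting $M\to+\infty$ in (2.2.1), we find $1/v\ge\Pi$. $\square$

**2.3. Corollary.** *The extension $K/k$ has transcendence degree $j$, and $F=\operatorname{Der}_kK$.*

*Proof.* Let $j'$ be the transcendence degree. We have $j'\ge j$, since $F\subset\operatorname{Der}_kK$. The ring $R$ contains $j'$ homogeneous elements which are algebraically independent over $k$. So $\rho(e)$ grows at least like $e^{j'}$, and 2.2 gives $j'\le j$. $\square$

## §3. Leaves of the Harder–Narasimhan foliations

We say that $\mathcal F$ is *conical* if $\mathfrak e\in F$, and *transverse* otherwise.

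Suppose that $\mathcal F$ is transverse. A derivation of $K$ which kills both $k$ and $\mathbb C(X)$ lies in $F\cap K\mathfrak e=0$. So $K$ is finite over the compositum $k\cdot\mathbb C(X)$. This compositum is the function field of a closed subvariety of $X_k=X\times_{\mathbb C}\operatorname{Spec}k$. We let $V$ be the normalization of that subvariety in $K$, and call it the *compactified leaf* of $\mathcal F$.

Thus $V$ is a normal projective $k$-variety of dimension $j$, finite over $X_k$. Over a small open set $U$, its coordinate ring is the integral closure $\Lambda(U)$ of $k\cdot\mathcal O(U)$ in $K$. The prime divisors $u$ of $V$ are divisorial valuations of $K/\mathbb C$ which are trivial on $k$. The pull-back of $\iota L$ is the fractional ideal generated locally by $\tau_U$. Hence the pull-back of $L$ is represented by the ample $\mathbb Q$-divisor
$$L_V=\sum_u b(u)\,u .$$

By specialization, condition 0.3 (a) also holds for subvarieties of $X_k$, with degrees computed over $k$. It therefore holds for subvarieties of $V$.

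**3.1. Proposition.** *We have $\Pi\le1$. Moreover:*

(1) *If $\mathcal F$ is conical, then $N\le1/\Pi$.*

(2) *If $\mathcal F$ is transverse, then $b(u)\le1/\Pi$ for every prime divisor $u$ of $V$.*

*Proof.* (1) Here $k\subset\mathbb C(X)$, and $\mathbb C(X)$ is the function field of a closed subvariety $W\subset X_k$ of dimension $j-1$. For large $e\in\iota\mathbb Z$ we have $kR_e=H^0(W,eL)$. By 0.3 (a), this space has dimension at least $(1+o(1))\,e^{j-1}/(j-1)!$.

Since $H$ is ample, every class of $\frac1N\mathbb Z$ modulo $\iota\mathbb Z$ contains the weight of a nonzero element of $R$. Multiplying by such elements, we get the same lower bound for all $e\in\frac1N\mathbb Z$. Different weights are linearly independent over $k$, so $\rho(e)\ge(N+o(1))\,e^j/j!$. Now 2.2 gives $1\le N\le1/\Pi$.

(2) Let $V'\to V$ be the normalized blow-up of the fractional ideal $(1,\tau_U)$. Write the pull-back of this ideal as $\mathcal O(\iota L_+)$. Both $L_+$ and $L_+-L_V$ are effective on $V'$. The coefficient of a prime divisor $u$ of $V$ in $L_+$ is $\max(b(u),0)$.

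Fix a large $e_0\in\iota\mathbb Z$. By 1.2 (1), the space $kR_{\le e_0}$ is contained in $H^0(V',e_0L_+)$. It contains $1$ and $R_{e_0}$, so it generates the sheaf $\mathcal O(e_0L_+)$. In particular $L_+$ is nef. The same space generates the field $K$, so it defines a birational morphism.

The products of $i$ of its elements therefore span a space of dimension $(e_0L_+)^j\,i^j/j!+o(i^j)$. This space lies in $kR_{\le ie_0}$, and 2.2 gives $L_+^j\le1/\Pi$. Since $L_+$ and $L_V$ are nef, we obtain
$$\frac1\Pi\ge L_+^j\ge L_+\cdot L_V^{j-1}\ge\sum_{b(u)>0}b(u)\,(L_V^{j-1}\cdot u).$$
Each degree $L_V^{j-1}\cdot u$ is at least $1$, which proves (2). The last sum is also at least $L_V^j\ge1$, whence $\Pi\le1$. $\square$

## §4. Simultaneous bounds for nested foliations

The next proposition turns information on the boundary of the leaves into a movable class on $X$. What matters is that one class serves for all the foliations.

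**4.1. Proposition.** *Let $\mathcal F_1\subset\cdots\subset\mathcal F_h$ be transverse foliations as in §3, with compactified leaves $V_1,\ldots,V_h$. Let $\gamma_1,\ldots,\gamma_h$ be rational numbers such that*
$$A(u)+\gamma_i\,b(u)\ge0\tag{4.1.1}$$
*for every $i$ and every prime divisor $u$ of $V_i$ with $b(u)\ne0$. Then there is $\lambda'\in\mathcal K$ such that $\deg_{\lambda'}\mathcal F_i\le\gamma_i$ for all $i$.*

*Proof.* Suppose that there is no such $\lambda'$. The compact convex set of vectors $(\deg_{\lambda'}\mathcal F_i-\gamma_i)_i$, $\lambda'\in\mathcal K$, can then be strictly separated from the negative orthant. So there are rational numbers $m_i\ge0$ and $e>\sum m_i\gamma_i$ such that $\sum m_ic_1(\mathcal F_i)-eL$ is positive on $\mathcal K$. This class lies in the interior of the effective cone.

After multiplying $e$ and the $m_i$ by a sufficiently divisible integer, we obtain a nonzero section
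$$\xi\in H^0\Big(Z,\bigotimes_i(\det\mathcal F_i)^{m_i}\Big),\qquad\text{homogeneous of weight }-e.$$
We may assume that $e$ and all the $m_i\gamma_i$ lie in $\iota\mathbb Z$. We shall contract $\xi$ with volume forms on the leaves, starting from the largest leaf, and end with a section of a negative line bundle on $V_1$.

Let $j_i$ be the rank of $\mathcal F_i$, and $k_i$ its field of constants. Let $\Lambda_i(U)$ be the coordinate ring of $V_i$ over a small open set $U$. Since $k_1\supset\cdots\supset k_h$, we have
$$\Lambda_1(U)\supset\cdots\supset\Lambda_h(U)\supset\Lambda_{h+1}(U):=\mathcal O(U).$$
Let $dz_i$ be the exterior product of the differentials of a transcendence basis of $k_i/\mathbb C$. Define $\theta_i\in\Omega^{j_i}_{K/k_i}$ by
$$\Omega=dz_i\wedge\theta_i .$$
For a prime divisor $u$ of $V_i$, we have $\operatorname{ord}_u\theta_i=A(u)-1$.

By a *test form* over $U$ we mean an exterior product of forms chosen among $d\tau/\tau$ and the $d\varphi$, $\varphi\in\mathcal O(U)$. Test forms are regular on $\pi^{-1}(U)$ and have weight zero. For $1\le l\le h+1$, and for test forms $\kappa_i$ of degree $j_i$ ($i<l$), put
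$$g_l=\Big\langle\xi,\ \bigotimes_{i<l}\kappa_i^{m_i}\otimes\bigotimes_{i\ge l}\theta_i^{m_i}\Big\rangle\in K,\qquad e_l=-e+\sum_{i\ge l}m_i\gamma_i .$$
We claim that, for all $U$ and all choices of the test forms,
$$g_l\in\tau^{e_l/\iota}\Lambda_l(U).\tag{4.1.2}$$

We argue by descending induction on $l$. The function $g_{h+1}$ is regular on $\pi^{-1}(U)$ and has weight $-e$, so (4.1.2) holds for $l=h+1$. Let $l\le h$. Since $\Lambda_l(U)$ is normal, it is enough to prove
$$u(g_l)\ge-e_l\,b(u)$$
for each prime divisor $u$ of $V_l$ lying over $U$.

*First case: $b(u)\ne0$.* As $V_l$ is finite over $X_{k_l}$, there are $\varphi_2,\ldots,\varphi_{j_l}\in\mathcal O(U)$ whose restrictions to $u$ are algebraically independent over $k_l$. Consider the test form
$$\kappa_l=\frac{d\tau}\tau\wedge d\varphi_2\wedge\cdots\wedge d\varphi_{j_l}.$$
Viewed on $V_l$, it has a simple pole along $u$, with nonzero residue because $u(\tau)\ne0$. Thus $\theta_l=\psi\kappa_l$ with $u(\psi)=A(u)$.

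For this choice of $\kappa_l$ we have $g_l=\psi^{m_l}g_{l+1}$. The induction hypothesis and the inclusion $\Lambda_{l+1}(U)\subset\Lambda_l(U)$ give $u(g_{l+1})\ge-e_{l+1}b(u)$. By (4.1.1),
$$u(g_l)\ge m_lA(u)-e_{l+1}\,b(u)\ge-e_l\,b(u).$$

*Second case: $b(u)=0$.* Now $u\ge0$ on $\mathcal O(U)[\tau^{\pm1}]$, so $u$ has a center on $\pi^{-1}(U)$. Take a small $\mathbb Q$-factorialization of the klt variety $Z$ ([BCHM10, Cor. 1.4.3]). Over a neighborhood of the center of $u$, take a finite cover $Z'$, étale in codimension one, on which each $\det\mathcal F_i$ has a generator $\xi_i$. Then $Z'$ is klt, and $u$ extends to a divisorial valuation $u'$ centered on $Z'$.

On $Z'$, the section $\xi$ is a regular multiple of $\bigotimes\xi_i^{m_i}$, and the functions $\langle\xi_i,\kappa_i\rangle$ are regular. It remains to see that $u'(\langle\xi_i,\theta_i\rangle)\ge0$ for $i\ge l$.

The contraction of $\Omega$ with $\xi_i$ is $\pm\langle\xi_i,\theta_i\rangle\,dz_i$, and this form is regular on the smooth locus of $Z'$. On a klt variety, such a form extends holomorphically to every resolution ([GKKP11, Thm. 1.4]). So it has no pole along $u'$. On the other hand, $u'$ is trivial on $k_i\subset k_l$. The transcendence basis of $k_i$ therefore stays algebraically independent on the divisor $u'$, and $dz_i$ has order zero along $u'$. Hence $u'(\langle\xi_i,\theta_i\rangle)\ge0$, and $u(g_l)\ge0$.

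This proves (4.1.2). The function $g_1$ involves no test form, so it is nonzero and independent of $U$. By (4.1.2) it is a global section of $e_1L_V$ on $V=V_1$. This is impossible, since $L_V$ is ample, $\dim V\ge1$ and $e_1<0$. $\square$

## §5. Proof of the Main Theorem

Assume that $c_n<r<t$. For $\lambda\in\mathcal K$, let $\sigma_j(\lambda)$ be the sum of the $j$ largest slopes of $T_Z$. Put $\sigma_0=c_0=0$ and
$$\Phi(\lambda)=\max_{0\le j\le n}\big(\sigma_j(\lambda)-c_j\big).$$
By 2.1 (3), $\Phi$ is lower semi-continuous on the compact set $\mathcal K$. Fix a class $\lambda$ where it reaches its minimum $\delta$. Since $\sigma_n=r$, we have
$$\delta\ge r-c_n>0.$$
Let $x_1\ge\cdots\ge x_n$ be the slopes for this class. Let $J$ be the set of indices $j$ with $\sigma_j(\lambda)-c_j=\delta$.

**5.1. Lemma.** *Let $j\in J$. Then $j>m$ and $x_j>0$. The Harder–Narasimhan filtration has a step $\mathcal F^{(j)}$ of rank $j$, and*
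$$x_1\cdots x_j\ge y_1\cdots y_j .$$

*Proof.* We have $x_1>0$, because $r>0$. Proposition 3.1, applied to the first step of the filtration, gives $x_1\le1$. So $\sigma_i(\lambda)\le i=c_i$ for $i\le m$, and therefore $j>m$.

The definition of $J$ gives
$$x_i+\cdots+x_j\ge y_i+\cdots+y_j\qquad(1\le i\le j).\tag{5.1.1}$$
In particular $x_j\ge y_j>0$. If $j<n$, it also gives $x_{j+1}\le y_{j+1}<y_j\le x_j$. Hence there is a step of rank $j$.

Put $w_1=1/x_1$, and $w_i=1/x_i-1/x_{i-1}\ge0$ for $2\le i\le j$. Multiplying (5.1.1) by $w_i$ and adding, we get
$$j\ge\sum_{i\le j}\frac{y_i}{x_i}.$$
The inequality between the arithmetic and geometric means now yields $\prod_{i\le j}(y_i/x_i)\le1$. $\square$

**5.2. Lemma.** *For $j\in J$, the foliation $\mathcal F^{(j)}$ is transverse. Every prime divisor $u$ of its compactified leaf with $b(u)\ne0$ satisfies $A(u)+c_jb(u)\ge0$.*

*Proof.* If $\mathcal F^{(j)}$ were conical, 3.1 (1) and 5.1 would give $N\le1/(y_1\cdots y_j)$. Since $r=p/N$ lies in $]c_j,t[$, this contradicts (0.4.1).

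Let $u$ lie over $U$, and put $b=b(u)$ and $\beta=-u(f_U)\in\mathbb Z$. By Lemma 1.2,
$$\beta\le b,\qquad A(u)\ge-r\beta .$$
There are three cases.

- If $b<0$, then $A(u)\ge-rb\ge-c_jb$, because $r>c_j$.
- If $\beta\le0<b$, then $A(u)\ge0\ge-c_jb$.
- If $\beta>0$, the fraction $-A(u)/\beta$ is at most $r$, hence smaller than $t$. By 3.1 (2) and 5.1, its denominator is at most $\beta\le b\le1/(y_1\cdots y_j)$. So (0.4.1) gives $-A(u)\le c_j\beta\le c_jb$. $\square$

**5.3.** *End of the proof.* By 5.2 and 4.1, there is $\lambda'\in\mathcal K$ such that $\deg_{\lambda'}\mathcal F^{(j)}\le c_j$ for all $j\in J$. Put $\lambda_\varepsilon=(1-\varepsilon)\lambda+\varepsilon\lambda'$, with $\varepsilon>0$ small.

If $j\notin J$, the convexity of $\sigma_j$ gives $\sigma_j(\lambda_\varepsilon)-c_j<\delta$.

Let $j\in J$. Then $j<n$, since $T_Z$ is conical. By 2.1, the smallest slope of $\mathcal F^{(j)}$ is a concave function of the class, and the largest slope of $T_Z/\mathcal F^{(j)}$ is a convex one. At $\lambda$ their values are $x_j>x_{j+1}$. So the first is still larger than the second at $\lambda_\varepsilon$, and $\mathcal F^{(j)}$ is a step of the filtration for $\lambda_\varepsilon$. Consequently
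$$\sigma_j(\lambda_\varepsilon)-c_j=\deg_{\lambda_\varepsilon}\mathcal F^{(j)}-c_j\le(1-\varepsilon)\delta<\delta .$$

Thus $\Phi(\lambda_\varepsilon)<\delta$, which contradicts the choice of $\lambda$. $\square$

## §6. Gaps for Fano indices and singularity exponents

**6.1.** *Proof of Theorem 0.2.* Let $q'=q(q+1)$ in case (1), and $q'=q(q+1)/a$ in case (2). Take $y_1=\cdots=y_m=1$ and
$$y_{m+1}=\frac aq-\frac1{q'},\qquad y_{m+1+i}=\frac1{S_{i-1}(q')+1}\quad(1\le i\le d-m).$$
In both cases $1>y_{m+1}\ge q/q'$, so the $y_j$ are ordered as in 0.4. For $j=m+1+i$, the recursion gives
$$t-c_j=\frac1{S_i(q')},\qquad y_1\cdots y_j=y_{m+1}\,\frac{q'}{S_i(q')}\ge q\,(t-c_j).$$

A fraction with denominator $\beta$ which is smaller than $t$ differs from $t$ by at least $1/(q\beta)$. If $\beta\le1/(y_1\cdots y_j)$, this is at least $t-c_j$. So (0.4.1) holds, and every $r\in\mathcal R_d$ with $r<t$ satisfies
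$$r\le c_{d+1}=t-1/S_{d-m}(q').$$
Since $S_{d-m}(q(q+1))=S_{d+1-m}(q)$, this proves (1) and the upper bound in (2).

In case (2) we have $y_{m+1}=a/(q+1)$, so every $y_j$ is the inverse of an integer. Let $H_1,\ldots,H_{d+1}$ be the coordinate hyperplanes of $\mathbb P^d$. The Fano orbifold $\big(\mathbb P^d,\sum(1-y_j)H_j\big)$, polarized by $\mathcal O(1)$, has index $c_{d+1}$. $\square$

**6.2. Corollary.** *In each dimension, the indices of admissible polarizations of Fano pairs satisfy the ascending chain condition.*

*Proof.* We must find a gap below any given $t>0$. If $t>n$, take $m=n$ in 0.4. Otherwise take $m=\lceil t\rceil-1$, and choose $y_{m+1},\ldots,y_n$ in turn as follows.

Put $\eta=t-c_{j-1}>0$. Choose a rational number $y_j\in\,]\eta/2,\eta[$ so close to $\eta$ that $]c_j,t[$ contains no fraction with denominator at most $2/(y_1\cdots y_{j-1}\eta)$. Then (0.4.1) holds. We also have $y_{m+1}<1$ and $y_{j+1}<t-c_j<y_j$. So $]c_n,t[$ is a nonempty interval containing no index. $\square$

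**6.3.** *Proof of Corollary 0.5.* Let $\mu:\widetilde Y\to Y$ be the plt blow-up. This means that $E=\mu^{-1}(0)$ is the only exceptional divisor, that $(\widetilde Y,E)$ is plt, and that $-E$ is $\mu$-ample. Put $c=c_0(f)$, and write $\mu^*\operatorname{div}f=\widetilde D+\operatorname{ord}_E(f)E$. Since $E$ computes $c$,
$$K_{\widetilde Y}+E+c\widetilde D=\mu^*(K_Y+c\operatorname{div}f),$$
and this pair is log canonical.

Let $\Delta$ be the different, defined by $K_E+\Delta=(K_{\widetilde Y}+E)|_E$. By adjunction ([K&al92, Chapters 16 and 17]):

- $(E,\Delta)$ is klt, with coefficients $1-1/m_P$;
- $D=\widetilde D|_E$ is $\Delta$-integral;
- $(E,\Delta+cD)$ is log canonical.

Moreover $D\equiv-\operatorname{ord}_E(f)E|_E$ is ample, and $-(K_E+\Delta)\equiv cD$. So $(E,\Delta)$ is a Fano pair of dimension $n-1$, and $D$ satisfies 0.3 (b). Condition 0.3 (a) is our hypothesis. We apply the Main Theorem with $t=1$ and $y_j=1/(S_{j-1}+1)$, as in 6.1. $\square$

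Without the hypothesis on degrees, one still gets an explicit bound. If $\iota D$ is Cartier, then $c/\iota\in\mathcal R_{n-1}$, and Theorem 0.2 with $t=1/\iota$ gives $1-c\ge\iota/S_n(\iota)$.

A companion conjecture, going back to [Kol94], concerns klt pairs of general type of dimension $p$ with standard coefficients. It predicts that their smallest volume is $S_{p+2}^{-p}$. The gaps at the integers prove this for complete intersections in arbitrary Fano pairs.

**6.4. Corollary.** *Let $(X,\Delta)$ be a Fano pair with $-(K_X+\Delta)\equiv rL$ and $L$ Cartier. Let $W\subset X$ be a normal complete intersection of dimension $p\ge1$, cut out by $k\ge1$ divisors $W_i\in|e_iL|$. If $K_W+\Delta_W=(K_X+\Delta+\sum W_i)|_W$ is ample, then*
$$(K_W+\Delta_W)^p\ge S_{p+2}^{-p}.$$
*The bound is sharp for every $p$.*

*Proof.* Put $e=\sum e_i\ge k$ and $d=p+k$. Then $K_W+\Delta_W\equiv(e-r)L|_W$, with $e>r$ and $L^p\cdot W\ge1$.

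If $e\le d+1$, Theorem 0.2 gives $e-r\ge1/S_{d+2-e}\ge1/S_{p+2}$. If $e>d+1$, then $e-r\ge1$, since $r\le d+1$ by 0.4 with $m=n$.

Equality holds for a general hyperplane in $\mathbb P^{p+1}$, when the coordinate hyperplanes are given the orders $2,3,7,\ldots,S_{p+1}+1$. $\square$

**6.5. Example.** The hypothesis of Corollary 0.5 can fail on smooth germs. The polynomial
$$f=z_1^2+z_2^3+z_3^7z_4+z_4^{37}$$
has degree $1554$ for the weights $(777,518,216,42)$. The corresponding weighted blow-up computes $c_0(f)=1553/1554$, which is consistent with Kollár's bound $1805/1806$. But $D$ has degree
$$1554/\operatorname{lcm}(518,216)=1/36$$
on the curve $z_1=z_4=0$ of $E$.

Condition 0.3 (a) is used only in Proposition 3.1. A proof of the full conjecture along these lines would need a substitute for that step.
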